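\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}
\title[Attenuation of plurisubharmonic singularities]
{Attenuation of singularities of plurisubharmonic functions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, after a projective modification with terminal singularities, any quasi-plurisubharmonic function is the sum of a divisorial term and a function with arbitrarily small singularities. This extends a theorem of Favre--Jonsson and Guedj from surfaces to all dimensions. We also sharpen the valuative criterion of integrability. Both results rest on a Dirichlet approximation theorem for valuations.
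\end{abstract}
\maketitle

\section{Introduction}

\subsection{Resolution problem on plurisubharmonic functions}
Let $\varphi\not\equiv-\infty$ be a quasi-plurisubharmonic (quasi-psh) function on a connected complex manifold $X$ of dimension $n$. A \emph{divisor over $X$} is a prime divisor $E$ on a smooth projective modification $\mu:Z\to V$ of an open set $V\subset X$. We write $\nu_E(\varphi)$ for the generic Lelong number of $\varphi\circ\mu$ along $E$. The \emph{log discrepancy} of $E$ is $A(E)=1+\ord_EK_{Z/X}$, where $K_{Z/X}$ is the Jacobian divisor.

When $\varphi$ has analytic singularities, Hironaka's theorem gives a modification on which $\varphi=\log|s_D|+O(1)$ for a divisor $D$. Here $|s_D|$ is the length of the canonical section of $D$ in a smooth metric. No such statement holds for general $\varphi$. It would force the jumping coefficients of the multiplier ideals $\mathscr I(c\varphi)$ to be discrete, whereas Guan and Li \cite{GL} constructed a function for which they have a cluster point. They also showed that $\varphi$ need not be equisingular to any function with generalized analytic singularities. For toric functions these phenomena were analysed in \cite{KS,Se,AS}.

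The usual substitute is Demailly's approximation of $\varphi$ by functions $\varphi_j$ with analytic singularities \cite{De92}. The error $\varphi-\varphi_j$ is small when measured on $X$. But the resolution of $\varphi_j$ depends on $j$, and the approximation theorem does not make the error small on that resolution.

On surfaces much more is true. Favre and Jonsson \cite{FJ} and Guedj \cite{Gu} proved the \emph{attenuation theorem}: after finitely many blow-ups, $\varphi=\log|s_D|+\rho$, where $\rho$ is quasi-psh and all its Lelong numbers are as small as we please. To our knowledge, no analogue has been available for $n\geq3$. This leads to the following problem.\\

\textbf{Question.} \emph{In arbitrary dimension, can the singularities of $\varphi$ be made divisorial by a modification, up to a remainder which is arbitrarily small on the modification itself?}\\

We give an affirmative answer, in which smooth surfaces are replaced by terminal spaces, as they are in the theory of minimal models.

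\begin{defn}
Let $\pi:Y\to X$ be a modification with $Y$ normal and $K_{Y/X}$ $\Q$-Cartier. Put
$$A_Y(E)=A(E)-\ord_EK_{Y/X},\qquad dV_Y=|s_{K_{Y/X}}|^{-2}\pi^*dV_X,$$
where $dV_X$ is a smooth positive volume form. The space $Y$ is \emph{terminal} if $A_Y(E)>1$ for every $E$ which is exceptional over $Y$.
\end{defn}

Thus $A_Y$ is the log discrepancy of $Y$, and $dV_Y$ is smooth and positive on $Y_{\rm reg}$. A terminal space is smooth outside a set of codimension at least three. Our main result is the following.

\begin{thm}\label{main}
Let $\varphi$ be quasi-psh on $X$, let $U\Subset X$ be open, and let $t$ be a positive integer. There exist a projective modification $\pi:Y\to U$ with $Y$ terminal, an effective $\Q$-Cartier $\Q$-divisor $D$ and a quasi-psh function $\rho$ on $Y$ such that
$$\varphi\circ\pi=\log|s_D|+\rho$$
and the following hold.
\begin{enumerate}
\item $\nu_E(\rho)\leq A_Y(E)/t$ for every divisor $E$ over $U$. In particular, $\nu(\rho,y)\leq n/t$ at every smooth point $y\in Y$.
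\item $e^{-2t\rho}$ is integrable with respect to $dV_Y$ near every point of $Y$.
\item $\pi$ is an isomorphism over $\{x\in U:\nu(\varphi,x)<1/(3t)\}$.
\end{enumerate}
\end{thm}

\begin{rem}
$(1)$ No K\"ahler or algebraicity assumption is made, and one can take $U=X$ when $X$ is compact. By the example in \cite{GL}, one cannot take $t=\infty$.

$(2)$ For $n=2$ the space $Y$ is smooth, and we recover the attenuation theorem. For $n\geq3$ we do not prove that $Y$ can be chosen smooth, or that $D$ can be chosen with normal crossings.
\end{rem}

\subsection{Integrability and approximation of valuations}
Let $o\in X$. A \emph{divisor over $(X,o)$} is a prime divisor on a smooth projective modification of the germ $(X,o)$. By the work of Boucksom, Favre and Jonsson \cite{BFJ} and the strong openness theorem of Guan and Zhou \cite{GZ}, a germ $f\neq0$ lies in $\mathscr I(\varphi)_o$ if and only if
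$$\inf_E\frac{A(E)+\ord_Ef-\nu_E(\varphi)}{A(E)}>0,$$
where $E$ runs over the divisors over $(X,o)$. Although the denominator is unbounded for $n\geq2$, it can be removed. Moreover, $\log|f|$ can be replaced by any plurisubharmonic function.

\begin{thm}\label{criterion}
For plurisubharmonic germs $\varphi,\psi\not\equiv-\infty$ at $o$, the following are equivalent.
\begin{enumerate}
\item $e^{2(\psi-\varphi)}$ is in $L^p$ near $o$ for some $p>1$.
\item $\inf_E\big(A(E)+\nu_E(\psi)-\nu_E(\varphi)\big)>0$.
\end{enumerate}
In particular, $f\in\mathscr I(\varphi)_o$ if and only if $\inf_E\big(A(E)+\ord_Ef-\nu_E(\varphi)\big)>0$.
\end{thm}

For $\psi=\log|f|$, this would follow from Dirichlet's theorem and the conjecture of Jonsson and Musta\c t\u a \cite{JM12,JM14} that jumping coefficients are computed by quasi-monomial valuations. They proved the conjecture in dimension two, and Xu \cite{Xu} proved it for log canonical thresholds of graded sequences of ideals. For Theorem \ref{main} we need weights more general than $\log|f|$, and we argue differently.

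Let $\kappa$ be a field of characteristic zero. Let $\cD_n$ be the set of valuations $v=c\ord_E$ of $\kappa(x_1,\dots,x_n)$, where $c\in\Q_{\geq0}$ and $E$ is a prime divisor on a normal birational model of $\mathbb A^n_\kappa$. The trivial valuation is included. Put
$$A(v)=c\big(1+\ord_E(dx_1\wedge\dots\wedge dx_n)\big),\qquad
\dist(v,w)=\sup_g\frac{|v(g)-w(g)|}{\deg g},$$
where $g$ runs over the nonconstant polynomials.

\begin{thm}\label{dirichlet}
Given positive integers $n,\Lambda$ and $\varepsilon>0$, there is $Q=Q(n,\Lambda,\varepsilon)$ with the following property. For every $\kappa$ and every $v\in\cD_n$, there exist a positive integer $q\leq Q$ and $w\in\cD_n$ with values in $\frac1q\Z$ such that
$$A(w)+\Lambda\dist(v,w)\leq A(v)+\frac{\varepsilon}{q}.$$
\end{thm}

\begin{rem}
For monomial $v$, this is Dirichlet's theorem on simultaneous approximation of the weights. The closest general result we know is Birkar's lower bound for log canonical thresholds on $\varepsilon$-log canonical pairs of bounded degree \cite[Theorem 1.8]{Bi}, which concerns effective boundaries. The two-sided estimate above also controls boundaries with a negative part, as our applications require.
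\end{rem}

\section{Some known results}

For a coherent ideal $\mathfrak a$, let $|\mathfrak a|$ denote the length of a system of local generators. We put
$$\fb_j=\mathscr I(2^j\varphi),\qquad\varphi_j=2^{-j}\log|\fb_j|,\qquad\Phi_j(v)=2^{-j}v(\fb_j),$$
and write $\Phi_j(E)$ for $\Phi_j(\ord_E)$. By definition, $e^{2(\varphi_j-\varphi)}\in L^{2^j}_{\rm loc}$.

\begin{thm}\emph{(\cite{De92,DEL}; see also \cite{BFJ,JM14}).}\label{demailly}
Locally $\varphi\leq\varphi_j+O(1)$. For every $E$,
$$\Phi_j(E)\leq\Phi_{j+1}(E)\leq\nu_E(\varphi)\leq\Phi_j(E)+2^{-j}A(E).$$
\end{thm}

Let ${\rm Val}_o$ be the space of nonnegative real valuations of $\cO_{X,o}$, with the topology of pointwise convergence.

\begin{thm}\emph{(\cite[Sections 3--5]{JM12}).}\label{JM}
The log discrepancy extends to a homogeneous lower semicontinuous function on ${\rm Val}_o$. It is linear in the weights of the monomial valuations of a normal crossing divisor. Moreover:
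\begin{enumerate}
\item $v(\mathfrak a)\leq\ord_o(\mathfrak a)A(v)$ whenever $A(v)<\infty$ and $\mathfrak a\neq0$.
\item Given $v$ and a log resolution of finitely many ideals, there is a monomial valuation $\bar v\leq v$ on this resolution which agrees with $v$ on these ideals and satisfies $A(\bar v)\leq A(v)$.
\item Let $\mathfrak p\subset\cO_{X,o}$ be a prime, and let $\kappa[[x_1,\dots,x_r]]$ be the completion of the local ring at $\mathfrak p$. Passing through the completion identifies the divisorial valuations centered at $\mathfrak p$ with those centered at the origin of $\mathbb A^r_\kappa$. It preserves value groups and log discrepancies.
\end{enumerate}
\end{thm}

We also need the existence of log canonical models.

\begin{thm}\emph{(\cite{BCHM}; in the analytic setting \cite{Fu,DHP}).}\label{BCHM}
Let $\mu:Z\to X$ be a projective modification with $Z$ smooth. Let $L$ be a nonnegative real combination of $\mu$-free divisors, and put $G=-K_{Z/X}-L$. Over any relatively compact open subset of $X$ there is a normal projective modification $\pi:Y\to X$ such that:
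\begin{enumerate}
\item every prime divisor of $Y$ is the transform of a prime divisor of $Z$;
\item the push-forward $G_Y$ of $G$ is $\mathbb R$-Cartier, and $-G_Y$ is $\pi$-ample;
\item $\ord_EG_Y\geq\ord_EG$ for every $E$.
\end{enumerate}
\end{thm}

Indeed, locally on $X$, Bertini's theorem gives $B\sim_{\mathbb R}L$ with $(Z,B)$ klt. The divisor $K_Z+B$ is $\mu$-big, and $Y$ is its log canonical model. The local models glue by uniqueness.

The next lemma is standard.

\begin{lem}\label{snc}
Let $H$ be a $\Q$-divisor on a smooth projective modification of $X$. Suppose that $c>0$ and $\ord_EH\leq cA(E)$ for all $E$ over $(X,o)$. Then the same inequality holds for all $E$ over a neighborhood of $o$, and $|s_H|^{-2}\in L^p$ near $o$ for $0<p<1/c$.
\end{lem}

\begin{proof}
Pass to a modification $Z$ on which $H$ and $K_{Z/X}$ are supported on a simple normal crossing divisor $\sum E_i$. Shrink $X$ so that every $E_i$ meets the fiber over $o$. Then $H\leq c(K_{Z/X}+\sum E_i)$. The first assertion follows from $\ord_E(\sum E_i)\leq A_Z(E)$, and the second from the change of variables formula.
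\end{proof}

We now recall the description of valuations by discs (cf.\ \cite{Be}). Write $x'=(x_1,\dots,x_{n-1})$, $z=x_n$ and $K=\kappa(x')$. For each $u\in\cD_{n-1}$, fix an extension to an algebraic closure $\overline K$. The \emph{roots} of $g\in\kappa[x',z]$ are its roots in $\overline K$ as a polynomial in $z$, always counted with multiplicity. Its leading coefficient is denoted by $c_g\in\kappa[x']$. For $a\in\overline K$ and $r\in\mathbb R$, the formula
\begin{equation}\label{disc}
[u;a,r](g)=\min_{l\geq0}\big(u(\partial_z^lg(a))+lr\big)
=u(c_g)+\sum_{g(b)=0}\min\big(r,u(b-a)\big)
\end{equation}
defines a valuation. It does not change when $a$ is replaced by another point of the disc $\Delta_u(a,r)=\{b:u(b-a)\geq r\}$. Two discs with the same $u$ and $r$ are equal or disjoint.

The elements of $\cD_n$ are exactly the valuations $[u;a,r]$ with $u\in\cD_{n-1}$ and $r\in\Q$, and
\begin{equation}\label{Adisc}
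A([u;a,r])=A(u)+r.
\end{equation}
To see this, extend $v\in\cD_n$ to $\overline K(z)$. By Abhyankar's inequality, $u=v|_K$ lies in $\cD_{n-1}$, and some rational function has residue transcendental over the residue field of $\overline K$. On factoring it, we find a function $(z-a)/c$ with the same property. Then $v=[u;a,u(c)]$. Conversely, over $K(a)$ the valuation \eqref{disc} is monomial in $z-a$ and a uniformizer of $u$ (in $z-a$ alone if $u$ is trivial). This gives \eqref{Adisc}, because in characteristic zero the quantity $c(1+\ord_E\omega)$ attached to $c\ord_E$ and a top-degree form $\omega$ is unchanged by finite extensions.

For the proof of Theorem \ref{dirichlet}, we establish two lemmas. A \emph{tropical polynomial of degree at most $e$}, for $e\in\mathbb N$, is a function
$$H(u,b)=\frac1N\min_l\big(u(h_l(x',b))+c_l\big),$$
where $N\geq1$ is an integer, $c_l\in\mathbb R$, and the finitely many $h_l\in\kappa[x',z]$ have degree at most $Ne$ and no common root. Sums and minima of tropical polynomials are tropical polynomials. The degree bounds add under sums, and their maximum is a bound for the minimum.

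\begin{lem}\label{norm}
Let $f\in\kappa[x',z]$ have degree $m$, and let $H$ be a tropical polynomial of degree at most $e$. For $v',w'\in\cD_{n-1}$,
$$\Big|\sum_{f(b)=0}H(v',b)-\sum_{f(b)=0}H(w',b)\Big|\leq3em\dist(v',w').$$
\end{lem}

\begin{proof}
Introduce variables $T_l$ and consider the resultant
$$R=c_f^{Ne}\prod_{f(b)=0}\Big(\sum_lT_lh_l(x',b)\Big)\in\kappa[x'][T].$$
It is nonzero. It has degree $Ne$ in the coefficients of $f$ and degree at most $m$ in those of $\sum T_lh_l$, so its degree in $x'$ is at most $2Nem$. For $u=v'$ or $w'$, take the Gauss extension with $u(T_l)=c_l$. Then
$$N\sum_{f(b)=0}H(u,b)=u(R)-Ne\,u(c_f).$$
When $v'$ is replaced by $w'$, the two terms on the right change by at most $2Nem\dist(v',w')$ and $Nem\dist(v',w')$ respectively.
\end{proof}

Fix a positive integer $\Lambda$. We call a disc \emph{heavy} if it contains at least $(\deg f)/\Lambda$ roots of some nonconstant $f\in\kappa[x',z]$. The next lemma says that a heavy disc survives a change of the valuation on $K$.

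\begin{lem}\label{lift}
Let $v=[v';a,r]\in\cD_n$, and suppose that $\Delta_{v'}(a,r)$ is heavy. Let $w'\in\cD_{n-1}$ have values in $\frac1{q'}\Z$, and let $\gamma>\dist(v',w')$ be rational. Then there exist $c\in\overline K$, a rational number $r_0\leq r$ and a positive integer $e\leq2\Lambda$ such that
$$\dist(v,[w';c,r_0])\leq C_\Lambda\gamma,\qquad w'(K(c)^\times)\subset\tfrac1{eq'}\Z,$$
where $C_\Lambda=6\Lambda(2\Lambda+3)(4\Lambda+1)$.
\end{lem}

\begin{proof}
Let $f$ have degree $m\geq1$ and at least $m/\Lambda$ roots in $\Delta_{v'}(a,r)$. Put
$$\tau=6\Lambda(2\Lambda+3)\gamma,\qquad r_0=r-4\Lambda\tau,\qquad v_s=[v';a,s].$$
Let $\Delta_1,\dots,\Delta_l$ be all the discs $\Delta_{w'}(b,r_0)$ which contain at least $m/(2\Lambda)$ roots of $f$. Let $w_1,\dots,w_l$ be the corresponding valuations $[w';b,r_0]$. The discs are disjoint, so $0\leq l\leq2\Lambda$.

We claim that $\dist(w_i,v_{r_0})\leq\tau$ for some $i$. Suppose not, and choose nonconstant $g_1,\dots,g_l$ with
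\begin{equation}\label{bad}
|w_i(g_i)-v_{r_0}(g_i)|>\tau\deg g_i.
\end{equation}
To each of the $l+2$ pairs $(g,s)=(g_1,r_0),\dots,(g_l,r_0),(f,r_0),(f,r)$, attach the function
$$(u,b)\longmapsto\frac{[u;b,s](g)-v_s(g)}{\deg g}.$$
By \eqref{disc}, these are tropical polynomials $G_1,\dots,G_{l+2}$ of degree at most $1$. Set
$$\Theta=\max\big(0,\ \tau-\max_i|G_i|\big).$$
With $S=\sum G_i$ and $P=\tau+\min_i\min(S+G_i,S-G_i)$, we have $\Theta=P-\min(P,S)$. Note that $S-G_i$ is the sum of the other $G_k$. Hence $\Theta$ is a difference of two tropical polynomials of degree at most $2\Lambda+3$.

Now $\Theta\geq0$, and $\Theta(v',b)=\tau$ for $b\in\Delta_{v'}(a,r)$. Lemma \ref{norm} gives
$$\sum_{f(b)=0}\Theta(w',b)\geq\frac{m\tau}{\Lambda}-6(2\Lambda+3)m\dist(v',w')>0.$$
So some root $b$ satisfies $|G_i(w',b)|<\tau$ for all $i$. By \eqref{disc}, $v_r(f)-v_{r_0}(f)\geq4\tau m$. The last two pairs therefore give
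$$[w';b,r](f)-[w';b,r_0](f)\geq2\tau m.$$
The left side is at most $4\Lambda\tau$ times the number of roots of $f$ in $\Delta_{w'}(b,r_0)$. Thus this disc is one of the $\Delta_i$. Then $|G_i(w',b)|<\tau$ contradicts \eqref{bad}, and the claim follows.

For the index $i$ of the claim, $\dist(v,w_i)\leq4\Lambda\tau+\tau=C_\Lambda\gamma$. Let $c$ be the arithmetic mean of the roots of $f$ in $\Delta_i$. Since $w'$ is trivial on $\Q$, we have $c\in\Delta_i$, so $w_i=[w';c,r_0]$.

Let $K^h\subset\overline K$ be the henselization of $(K,w')$; it has the same value group as $K$. The Galois group of $\overline K/K^h$ preserves $w'$ and permutes the roots of $f$. It therefore permutes $\Delta_1,\dots,\Delta_l$, and $[K^h(c):K^h]\leq l\leq2\Lambda$. Take for $e$ the ramification index of this extension.
\end{proof}

Theorems \ref{main} and \ref{criterion} will use Theorem \ref{dirichlet} through the following lemma. The compactness argument in its proof is modelled on \cite{JM12}. A function on ${\rm Val}_o$ is \emph{of ideal type} if it has the form $v\mapsto c\,v(\mathfrak a)$, with $c\geq0$ and $\mathfrak a\neq0$.

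\begin{lem}\label{gap}
Let $\Gamma_j,B_j$ $(j\geq1)$ be of ideal type, and put $u_j=A+\Gamma_j-B_j$. Let $C,\varepsilon>0$, and let $\eta_j>0$ tend to $0$. Suppose that, on all divisors over $(X,o)$ and for all $i\leq j$,
$$\Gamma_i\leq\Gamma_j\leq CA,\qquad B_j\leq CA,\qquad B_j\leq B_i+\eta_iA,\qquad u_j\geq\varepsilon-\eta_jA.$$
Then there is $\delta>0$ such that, for all large $j$, we have $u_j\geq\delta A$ on all divisors over $(X,o)$.
\end{lem}

\begin{proof}
We may assume $\varepsilon\leq1$. If the conclusion fails, there are $j_k\to\infty$ and divisorial valuations $v_k$ with $A(v_k)=1$ and $u_{j_k}(v_k)<1/k$. For $i\leq j_k$ we have $u_i(v_k)<1/k+\eta_i$. By Theorem \ref{JM}(1) and Tychonoff's theorem, $(v_k)$ has a cluster point $v\in{\rm Val}_o$. It satisfies
$$A(v)\leq1,\qquad1+\Gamma_i(v)-B_i(v)\leq\eta_i\quad\text{for all }i.$$
In particular, $v$ is nontrivial. Let $\mathfrak p=\{v>0\}$ be its center, and put $\lambda=v(\mathfrak p)>0$. Let $\kappa[[x_1,\dots,x_r]]$ be the completion at $\mathfrak p$. Fix an integer $\Lambda\geq r+32(C+1)/\lambda$, and let $Q=Q(r,\Lambda,\varepsilon/2)$. Then fix $i$ with $5\eta_i<\varepsilon/(2Q)$.

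Apply Theorem \ref{JM}(2) to $\mathfrak p$ and the ideals defining $\Gamma_i$ and $B_i$. Move the positive weights of $\bar v$ to nearby rational numbers. We obtain a $\Q$-valued divisorial valuation $v_0$ centered at $\mathfrak p$ with
$$v_0(\mathfrak p)\geq\lambda/2,\qquad A(v_0)\leq2,\qquad u_i(v_0)\leq2\eta_i.$$
Regard $v_0$ as an element of $\cD_r$. Theorem \ref{dirichlet} gives $q\leq Q$ and $w$ with values in $\frac1q\Z$ such that, for $d=\dist(v_0,w)$,
\begin{equation}\label{approx}
A(w)+\Lambda d\leq A(v_0)+\frac\varepsilon{2q}\leq3.
\end{equation}
The form $\bigwedge dx_l/x_l$ has at most simple poles on any model, so $A(w)\geq\sum w(x_l)\geq-rd$. Hence $d\leq3/(\Lambda-r)\leq\lambda/8$, and $w(x_l)\geq\lambda/4$ for all $l$. Thus $w$ is centered at the origin. By Theorem \ref{JM}(3), $qw$ is a positive integer multiple of $\ord_E$ for a divisor $E$ over $(X,o)$. The last hypothesis gives
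\begin{equation}\label{lower}
u_i(w)\geq\varepsilon/q-3\eta_i.
\end{equation}

We next compare $v_0$ and $w$ on a nonzero power series $g$. Let $g_N$ be its Taylor polynomial of degree $N=\lfloor4v_0(g)/\lambda\rfloor$. Both valuations exceed $v_0(g)$ on $g-g_N$. Therefore $v_0(g_N)=v_0(g)$, and
$$w(g)\geq\min\big(w(g_N),v_0(g)\big)\geq(1-4d/\lambda)v_0(g).$$
The same holds with $v_0$ and $w$ exchanged. As $4d/\lambda\leq1/2$, we get $|w(g)-v_0(g)|\leq(8d/\lambda)v_0(g)$. Since $\Gamma_i(v_0)+B_i(v_0)\leq4C$, it follows that
$$|\Gamma_i(w)-\Gamma_i(v_0)|+|B_i(w)-B_i(v_0)|\leq32Cd/\lambda\leq\Lambda d.$$
Together with \eqref{approx}, this gives $u_i(w)\leq2\eta_i+\varepsilon/(2q)$. This contradicts \eqref{lower}, by the choice of $i$.
\end{proof}

\section{Proof of main results}

The first two proofs use Lemma \ref{gap}, and hence Theorem \ref{dirichlet}. The proof of that theorem, given last, uses only Lemma \ref{lift}.\\

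\noindent\textbf{\emph{Proof of Theorem} \ref{main}.}
We work on a relatively compact neighborhood of $\overline U$. The model $Y$ will be obtained by contracting a log resolution of one ideal $\fb_j$. The point is to bound $A_Y/A$ from below independently of $j$.

\emph{Step 1. A uniform estimate.}
Let $\mu_j:Z_j\to X$ be a log resolution of $\fb_j$ by blow-ups with smooth centers. Write $\fb_j\cO_{Z_j}=\cO(-2^jF_j)$, and put $G_j=tF_j-K_{Z_j/X}$. For every $E$,
$$\ord_EG_j=t\Phi_j(E)-A(E)+A_{Z_j}(E)\geq t\Phi_j(E)-A(E)+1,$$
with equality when $E$ is a divisor on $Z_j$. For sufficiently divisible $k$, it follows that $\mathfrak g_{j,k}=\mu_{j*}\cO(-kG_j)$ is the sheaf of holomorphic functions $g$ with
\begin{equation}\label{adjoint}
\ord_Eg\geq k\big(t\Phi_j(E)-A(E)+1\big)\quad\text{for all }E.
\end{equation}

Apply Theorem \ref{BCHM} with $L=-tF_j$. We obtain a model $\pi_j:Y_j\to X$, and we put $\Gamma_j(E)=\ord_E(G_j)_{Y_j}$. By (1) and (3) of that theorem, $\mathfrak g_{j,k}=\pi_{j*}\cO(-k(G_j)_{Y_j})$. By (2),
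$$\Gamma_j(E)=\tfrac1k\ord_E\mathfrak g_{j,k}\quad\text{for all $E$ and all sufficiently divisible $k$}.$$
So $\Gamma_j$ is of ideal type. From \eqref{adjoint} we have $\mathfrak g_{j+1,k}\subset\mathfrak g_{j,k}$ and $\fb_j^{kt/2^j}\subset\mathfrak g_{j,k}$. Hence
$$\Gamma_j\leq\Gamma_{j+1},\qquad\Gamma_j\leq t\Phi_j,\qquad u_j:=A+\Gamma_j-t\Phi_j\geq1.$$
By Theorems \ref{demailly} and \ref{JM}(1), $t\Phi_j\leq t(\Phi_0+A)\leq CA$, with $C$ independent of $j$. Thus Lemma \ref{gap} applies at each $x\in\overline U$, with $B_j=t\Phi_j$ and $\eta_j=t2^{-j}$.

We get $\delta_x\in(0,1)$ and an index $i$, with $t2^{-i}\leq\delta_x/2$, such that $u_i\geq\delta_xA$ over $(X,x)$. By Lemma \ref{snc}, this holds over a neighborhood of $x$. Over the same neighborhood, $u_j\geq u_i-t2^{-i}A\geq\delta_xA/2$ for all $j\geq i$. Since $\overline U$ is compact, there is $\delta\in(0,1/6)$ such that
\begin{equation}\label{uniform}
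A+\Gamma_j-t\Phi_j\geq2\delta A\quad\text{over $U$, for all large $j$}.
\end{equation}
Fix such a $j$ with $t2^{-j}<\delta$, and write $\mu,Z,F$ for $\mu_j,Z_j,F_j$.

\emph{Step 2. Construction of $Y$.}
Choose an effective $\mu$-exceptional divisor $P$, containing all the exceptional divisors, such that $Z$ is the blow-up of an ideal $\mathfrak c$ with $\mathfrak c\cO_Z=\cO(-P)$. Choose $s>t$ and $\eta>0$ such that $1,s,\eta$ are linearly independent over $\Q$ and
\begin{equation}\label{small}
\ord_E\big((s-t)F+\eta P\big)\leq\delta A(E)\quad\text{for all $E$ over $U$}.
\end{equation}
This is possible by Theorem \ref{JM}(1). Let $\pi:Y\to X$ be given by Theorem \ref{BCHM} for $L=-sF-\eta P$. Thus
$$G=sF+\eta P-K_{Z/X},\qquad G_Y=sF_Y+\eta P_Y-K_{Y/X}.$$
The divisor $G_Y$ is $\mathbb R$-Cartier. By linear independence, each of $F_Y$, $P_Y$ and $K_{Y/X}$ is $\Q$-Cartier. Put $D=F_Y$. As $Y$ is normal, $\fb_j\cO_Y\subset\cO(-2^jD)$ and $\mathfrak c\cO_Y\subset\cO(-P_Y)$. Hence, for all $E$,
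\begin{equation}\label{push}
\ord_ED\leq\ord_EF,\qquad\ord_EP_Y\leq\ord_EP.
\end{equation}

By definition,
\begin{equation}\label{AY}
A_Y(E)=A(E)+\ord_E(G_Y-sD-\eta P_Y).
\end{equation}
Theorem \ref{BCHM}(3) and \eqref{push} give
$$A_Y(E)\geq A_Z(E)+\eta(\ord_EP-\ord_EP_Y)\geq1.$$
Suppose that $A_Y(E)=1$. Then $E$ is a divisor on $Z$, and $\ord_EP=\ord_EP_Y$. For divisible $k$, the ideal $\mathfrak c^k\cO_Y$ therefore equals the invertible ideal $\cO(-kP_Y)$ near a general point of the center of $E$ on $Y$. By the universal property of the blow-up, $Y\dashrightarrow Z$ is holomorphic there. So this center dominates $E$ and has dimension $n-1$. This proves that $Y$ is terminal.

\emph{Step 3. Comparison of $A_Y$ with $A$.}
We claim that
\begin{equation}\label{GY}
\ord_EG_Y\geq\Gamma_j(E)\quad\text{for all }E.
\end{equation}
Let $G'=s'F_Y+\eta'P_Y-K_{Y/X}$, with $(s',\eta')$ rational and close to $(s,\eta)$. Then $-G'$ is $\pi$-ample. Also $\ord_EG'\geq\ord_EG_j$ for every prime divisor $E$ of $Z$. For non-exceptional $E$ this holds because $s'>t$. For the finitely many exceptional $E$ it follows from
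$$\ord_EG_Y\geq\ord_EG\geq\ord_EG_j+\eta.$$
Hence $\pi_*\cO(-kG')\subset\mathfrak g_{j,k}$ for divisible $k$. Since $-kG'$ is $\pi$-free, $\ord_EG'\geq\Gamma_j(E)$ for all $E$. Letting $(s',\eta')\to(s,\eta)$ proves \eqref{GY}.

Insert \eqref{GY} in \eqref{AY}, and use \eqref{push}, \eqref{small} and \eqref{uniform}. For all $E$ over $U$ we obtain
\begin{equation}\label{key}
\begin{split}
A_Y(E)&\geq A(E)+\Gamma_j(E)-t\ord_ED-\delta A(E)\\
&\geq t\big(\Phi_j(E)-\ord_ED\big)+\delta A(E).
\end{split}
\end{equation}

\emph{Step 4. The remainder.}
Put $\rho=\varphi\circ\pi-\log|s_D|$. Since $\varphi\leq\varphi_j+O(1)$ and $\fb_j\cO_Y\subset\cO(-2^jD)$, the function $\rho$ is locally bounded above. It therefore extends across $D$ as a quasi-psh function on the normal space $Y$. By Theorem \ref{demailly} and \eqref{key},
$$t\nu_E(\rho)\leq t\big(\Phi_j(E)-\ord_ED\big)+t2^{-j}A(E)\leq A_Y(E).$$
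Applying this also to the blow-up of a smooth point of $Y$, we get (1).

For (2), let $H=t(F-D)+K_{Y/X}$ on a common resolution of $Y$ and $Z$. Up to a locally bounded factor,
$$e^{-2t\rho}dV_Y=e^{2t(\varphi_j-\varphi)}\,|s_H|^{-2}\,dV_X.$$
The first factor on the right is locally in $L^{2^j/t}$. By \eqref{key}, $\ord_EH\leq(1-\delta)A(E)$. By Lemma \ref{snc}, the second factor is locally in $L^p$ for $p<1/(1-\delta)$. As $t2^{-j}<\delta$, H\"older's inequality gives (2).

Finally, let $E$ be a $\pi$-exceptional prime divisor on $Y$, so that $A(E)\geq2$. By \eqref{GY} and \eqref{small},
$$0\leq\ord_EG_Y\leq t\Phi_j(E)+\delta A(E)-A(E)+1.$$
Hence $t\Phi_j(E)\geq A(E)/3$. For $x\in\pi(E)$ we have
$$\Phi_j(E)\leq2^{-j}\ord_x(\fb_j)A(E)\leq\nu(\varphi,x)A(E),$$
so $\nu(\varphi,x)\geq1/(3t)$. Thus $\pi$ has no exceptional divisor over the open set in (3). Since $X$ is smooth, the $\pi$-ample divisor $-G_Y$ is a pull-back over that set. So $\pi$ is finite there, hence an isomorphism.
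\hfill$\Box$\\

\noindent\textbf{\emph{Proof of Theorem} \ref{criterion}.}
Assume (1), and let $E$ be a divisor over $(X,o)$. Near a very general point of $E=\{y=0\}$, write $\psi=\nu_E(\psi)\log|y|+\psi'$, where $\psi'$ has Lelong number zero at that point. By Skoda's theorem, each power of $e^{-\psi'}$ is integrable near that point. Also $\varphi\leq\nu_E(\varphi)\log|y|+O(1)$. By a change of variables and H\"older's inequality, the function
$$|y|^{2c(A(E)-1+p\nu_E(\psi)-p\nu_E(\varphi))}$$
is integrable near that point for all $0<c<1$. Therefore $p(\nu_E(\varphi)-\nu_E(\psi))\leq A(E)$, and the infimum in (2) is at least $1-1/p$.

Conversely, let $\varepsilon>0$ be the infimum in (2). Attach $\psi_j,\Psi_j$ to $\psi$ in the same way as $\varphi_j,\Phi_j$ are attached to $\varphi$. By Theorem \ref{demailly},
$$A+\Psi_j-\Phi_j\geq\varepsilon-2^{-j}A.$$
So Lemma \ref{gap} applies with $\Gamma_j=\Psi_j$, $B_j=\Phi_j$ and $\eta_j=2^{-j}$. There are $\delta\in(0,1)$ and $j$ with $2^{-j}<\delta$ and $\Phi_j-\Psi_j\leq(1-\delta)A$. Near $o$,
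$$e^{2(\psi-\varphi)}\leq Ce^{2(\psi_j-\varphi_j)}e^{2(\varphi_j-\varphi)}.$$
By Lemma \ref{snc} and H\"older's inequality, the right side is in $L^p$ whenever $1>1/p>1-\delta+2^{-j}$. This proves (1).

For $\psi=\log|f|$, condition (1) is equivalent to $f\in\mathscr I(\varphi)_o$, by strong openness \cite{GZ}.
\hfill$\Box$\\

\noindent\textbf{\emph{Proof of Theorem} \ref{dirichlet}.}
We use induction on $n$, starting from $n=0$, where there is only the trivial valuation and $A=\dist=0$. Write $v=[v';a,r]$ and $v_s=[v';a,s]$.

We first reduce to the case where $\Delta_{v'}(a,r)$ is heavy. Let $s^*$ be the supremum of the $s\leq r$ for which $\Delta_{v'}(a,s)$ is heavy. Such $s$ exist, as one sees by taking $f=z$. Let $s<s^*$ be rational, so that $\Delta_{v'}(a,s)$ is heavy. By \eqref{disc}, the function $\sigma\mapsto v_\sigma(g)$ has slopes in $[0,\deg g]$, and its slopes on $(s^*,r)$ are at most $(\deg g)/\Lambda$. Hence
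$$\dist(v,v_s)\leq(r-s^*)/\Lambda+(s^*-s),$$
and \eqref{Adisc} gives
$$A(v_s)+\Lambda\dist(v,v_s)\leq A(v)+\Lambda(s^*-s).$$
Suppose that the theorem holds for heavy discs, with $\varepsilon/2$ in place of $\varepsilon$ and with bound $Q$. Choose $s$ with $\Lambda(s^*-s)\leq\varepsilon/(2Q)$. The theorem for $v$ then follows from the triangle inequality.

Assume now that $\Delta_{v'}(a,r)$ is heavy. Fix an integer $M\geq2(1+\Lambda)/\varepsilon$, and put
$$\Lambda'=\Lambda C_\Lambda,\qquad\varepsilon'=\frac{\varepsilon}{8\Lambda M}.$$
By induction, there are $q'\leq Q(n-1,\Lambda',\varepsilon')$ and $w'\in\cD_{n-1}$ with values in $\frac1{q'}\Z$ such that $A(w')+\Lambda'\dist(v',w')\leq A(v')+\varepsilon'/q'$. Choose a rational $\gamma>\dist(v',w')$ with
$$A(w')+\Lambda'\gamma\leq A(v')+2\varepsilon'/q'.$$
Let $c,r_0,e$ be given by Lemma \ref{lift}. Apply the classical Dirichlet theorem to the number $eq'r_0$. It gives a positive integer $k\leq M$ such that, for $q=keq'$, there is $r_1\in\frac1q\Z$ with $|r_1-r_0|\leq1/(Mq)$.

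Put $w=[w';c,r_1]$. By the first formula in \eqref{disc}, $w$ has values in $\frac1q\Z$. Moreover,
$$\dist(v,w)\leq C_\Lambda\gamma+\frac1{Mq},\qquad A(w)\leq A(w')+r+\frac1{Mq}.$$
Since $q\leq2\Lambda Mq'$, we conclude that
$$A(w)+\Lambda\dist(v,w)\leq A(v')+r+\frac{2\varepsilon'}{q'}+\frac{1+\Lambda}{Mq}\leq A(v)+\frac\varepsilon q.$$
The bound $q\leq2\Lambda M\,Q(n-1,\Lambda',\varepsilon')$ depends only on $n$, $\Lambda$ and $\varepsilon$.
\hfill$\Box$

\end{document}
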